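# Group laws without a satisfiability gap, and a counterexample to the Lévai–Pyber conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Gustafson's 5/8 theorem has no analogue for general group laws, which answers a question of Dixon. The equation $x^n=1$ has no satisfiability gap whenever $n$ is not squarefree, and the $n$-Engel law has a gap if and only if $n\le 2$. We also disprove the Lévai–Pyber conjecture (Kourovka Notebook, Problem 14.53), even for 2-generator pro-$p$ groups. The main tool is that the $p^2$-th power map of a finite $p$-group can realise any homogeneous function between $\mathbb F_p$-vector spaces. In the opposite direction, every multilinear commutator law has a gap, including solvability of any given derived length.

## 1. Introduction

For a word $w$ in $r$ variables and a finite group $G$, let $P_G(w)$ be the probability that $r$ independent uniform elements of $G$ satisfy $w=1$. The word $w$ *has a gap* if there is an $\varepsilon>0$ such that $P_G(w)\le 1-\varepsilon$ for every finite group $G$ in which $w$ is not a law.

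We write $[x,y]=x^{-1}y^{-1}xy$. The Engel words are $[x,{}_1y]=[x,y]$ and $[x,{}_{n+1}y]=[[x,{}_ny],y]$. Throughout, $p$ is a prime.

### 1.1. Two problems, and what was known

**The gap problem.** *Does every word have a gap?*

This question of Dixon [Di] is recorded as open by Larsen and Shalev [LS2] and by Amir, Blachar, Gerasimova and Kozma [ABGK, Question 1.1]. Bumpus and Kocsis [BK] settled its one-variable analogue for Heyting algebras. They note in their paragraph 1.3 that for groups it is open even in one variable.

All previous results for finite groups were positive. Gaps are known for:

- $[x,y]$ (Gustafson [Gu]) and the left-normed commutators $[x_1,\dots,x_r]$ (Lescot [Le]);
- $x^2$ (elementary) and $x^3$ (Laffey [La1]);
- $[x,y^2]$ and $[x,y^3]$ (Kocsis [Ko]);
- the 2-Engel and metabelian words (Delizia, Jezernik, Moravec and Nicotera [DJMN]);
- $[w,y]$, where $w$ has a gap and $y$ is a new variable (see [ABGK, §4]).

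Mann and Martínez [MM] proved that every $x^n$ has a gap among groups with a fixed number of generators.

The introduction of [ABGK] also lists $x^4$, citing Laffey [La2]. To my knowledge Laffey's bound concerns groups that are not 2-groups. Section 1.2 shows that there is no such bound for 2-groups.

**The Lévai–Pyber conjecture** ([LP]; [KN, Problem 14.53]). *If the solutions of $x^n=1$ in a profinite group have positive Haar measure, then they contain a coset of an open subgroup.*

This is known for $n=2$ [LP] and for $n=3$ (Abdollahi and Soleimani Malekan [AS]). It also holds in compact analytic groups over non-archimedean local fields, where the corresponding statement is true for every word (Kionke, Otmen, Toti, Vannacci and Weigel [KOTVW]).

We answer both problems in the negative.

### 1.2. The simplest counterexample

Let $V=\mathbb F_2^d$ and $0\ne c\in V$. Let $E$ be generated by involutions $e_s$ ($s\in V$) and a central involution $z$, where $[e_s,e_{s+c}]=z$ and all other pairs of generators commute. Thus $E$ is a central product of dihedral groups of order 8. Let $V$ act by translating indices, and put $G=E\rtimes V$.

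Up to a factor $z$, each $e\in E$ is the product of the $e_s$ over a unique set $S\subseteq V$, its support. We have $e^2=z^m$, where $m$ is the number of pairs $\{s,s+c\}$ contained in $S$. For $v\in V$, the element $(ev)^2\in E$ has support $S\,\triangle\,(S+v)$.

- If $v=0$, this set is empty.
- If $v\ne 0,c$, translation by $v$ matches the pairs in this set two by two, so their number is even.
- If $v=c$, the number of pairs in this set is congruent to $|S|$ modulo 2.

So $(ev)^4\neq1$ exactly when $v=c$ and $|S|$ is odd. Therefore
$$P_G(x^4)=1-2^{-d-1}.$$

### 1.3. Results

Call $w$ *undetectable in $p$-groups* if for all $k\geq 1$ and $\varepsilon>0$ there is a finite $p$-group $G$ such that:

- $w$ is not a law in $G$;
- with probability greater than $1-\varepsilon$, $k$ independent uniform elements of $G$ generate a subgroup in which $w$ is a law.

Such a word has no gap. Nor does any other word that defines the same class of finite groups.

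**Theorem A.**

1. *If $u$ is any nontrivial word and $p^2\mid n$, then $u^n$ is undetectable in $p$-groups. In particular, $x^n$ has no gap when $n$ is not squarefree.*
2. *For every $n\ge3$, the word $[x,{}_ny]$ is undetectable in 2-groups. Hence, by [Gu] and [DJMN], the $n$-Engel word has a gap if and only if $n\le2$.*

**Theorem B.** *Let $\varepsilon>0$.*

1. *If $p^2\mid n$, there is a pro-$p$ group in which the solutions of $x^n=1$ have measure at least $1-\varepsilon$ and contain no coset of an open subgroup.*
2. *There is a 2-generator residually finite-$p$ group $\Gamma$ such that $P_G(x^{p^3})\ge 1-1/p-\varepsilon$ for every finite quotient $G$ of $\Gamma$, although $x^{p^3}=1$ does not hold identically on any coset of a finite-index subgroup of $\Gamma$. Hence the Lévai–Pyber conjecture fails for 2-generator pro-$p$ groups.*

In the terminology of [LS1], part (2) gives a probabilistic identity of a finitely generated residually finite group that is not a coset identity.

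The gap problem has a weaker form, in which $\varepsilon$ may depend on the number of generators [ABGK, §2.2]. This fails too.

**Theorem C.** *The word $[x,y]^{p^2}$ has no gap among 2-generator finite $p$-groups.*

Theorems B(2) and C rest on the following realisation theorem.

**Theorem D.** *Let $V$ and $Z$ be finite $\mathbb F_p$-vector spaces. Let $f:V\to Z$ be any function with $f(\lambda v)=\lambda f(v)$ for all $\lambda\in\mathbb F_p$ and $v\in V$. Then there are a finite $p$-group $G$ containing $Z$ as a central subgroup, and an epimorphism $\pi:G\to V$, such that*
$$g^{p^2}=f(\pi(g))\qquad\text{for all }g\in G.$$

For $p=2$ the only condition on $f$ is $f(0)=0$. In particular, every dyadic rational in $(0,1]$ equals $P_G(x^4)$ for some finite 2-group $G$.

Theorem D also shows that a power law holding with probability close to 1 puts no bound on the exponent.

**Theorem E.** *For every abelian group $A$ and every $d\geq 1$, there is a group $\Gamma=A^m\rtimes G$, with $m\ge1$ and $G$ a finite $p$-group, in which every element outside a normal subgroup of index $p^d$ has order $p^3$.*

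Our last result is positive. A *multilinear commutator* of weight 1 is a variable. If $u$ and $v$ are multilinear commutators in disjoint variables, then so is $[u,v]$, and the weights add.

**Theorem F.** *If a multilinear commutator $w$ of weight $r$ is not a law in the finite group $G$, then $P_G(w)\le 1-2^{-r}$. In particular, for every $k$, the word defining solvability of derived length at most $k$ has a gap.*

The proofs use only textbook group theory. The device of a class-two group whose generators are permuted by a top group is borrowed from the constructions of non-finitely based varieties by Vaughan-Lee [VL] and Bryant [Br].

## 2. Prescribing the power map

### 2.1. The basic group

Fix $V=\mathbb F_p^d$ and $0\neq c\in V$. Let $D$ be the ring of functions $V\to\mathbb F_p$ with pointwise operations. Put $(\tau_va)(s)=a(s+v)$ and $\sigma=\tau_c$. Form the truncated skew polynomial ring
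$$\mathcal R=D\oplus Dt\oplus\dots\oplus Dt^p,\qquad (at^i)(bt^j)=a\,\sigma^i(b)\,t^{i+j},\qquad t^{p+1}=0 .$$
The ideal $J=Dt\oplus\dots\oplus Dt^p$ satisfies $J^{p+1}=0$. So $U=1+J$ is a finite $p$-group, and $1+Dt^p\cong(D,+)$ is central in $U$.

Each $\tau_v$ commutes with $\sigma$, so it acts coefficientwise as an automorphism of $\mathcal R$. Form $U\rtimes V$, with $vuv^{-1}=\tau_v(u)$.

Let $D^\sigma$ be the space of functions that are constant on the cosets of $\langle c\rangle$. Define
$$\ell:D^\sigma\to\mathbb F_p,\qquad \ell(b)=\sum_{s\in V/\langle c\rangle}b(s),$$
with one term for each coset. This functional is surjective and translation-invariant. Hence
$$K=\{1+bt^p: b\in D^\sigma,\ \ell(b)=0\}$$
is normal in $U\rtimes V$. Put
$$W=W_c=(U\rtimes V)/K.$$
There is a central element $z\in W$ of order $p$ such that $1+bt^p$ has image $z^{\ell(b)}$ for all $b\in D^\sigma$.

For $g=uvK$ with $u\equiv1+at\pmod{J^2}$, set
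$$\pi(g)=v,\qquad \eta(g)=\sum_{s\in V}a(s).$$
The coefficient of $t$ is additive on $U$, and the sum defining $\eta$ is translation-invariant. So $(\pi,\eta):W\to V\times\mathbb F_p$ is an epimorphism. Its kernel contains $z$.

**Lemma 2.1.** *For all $g\in W$,*
$$g^{p^2}=\begin{cases}z^{\eta(g)}&\text{if }\pi(g)\in\langle c\rangle\setminus\{0\},\\ 1&\text{otherwise.}\end{cases}$$

*Proof.* Write $g=uvK$ as above. Then
$$(uv)^p=u\,\tau_v(u)\cdots\tau_{(p-1)v}(u)=1+y,$$
where $y\equiv\nu t\pmod{J^2}$ and $\nu=\sum_{j=0}^{p-1}\tau_{jv}a$. Since $\mathcal R$ has characteristic $p$ and $J^{p+1}=0$,
$$(uv)^{p^2}=1+y^p=1+(\nu t)^p=1+bt^p,\qquad b=\prod_{i=0}^{p-1}\sigma^i(\nu)\in D^\sigma .$$
Thus $g^{p^2}=z^{\ell(b)}$. There are three cases.

If $v=0$, then $\nu=pa=0$, so $b=0$.

If $v\notin\langle c\rangle$, then $\nu$ is $\tau_v$-invariant, and hence so is $b$. Translation by $v$ permutes $V/\langle c\rangle$ in orbits of size $p$. So $\ell(b)=0$.

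If $v\in\langle c\rangle\setminus\{0\}$, then $\nu(s)$ is the sum of $a$ over $s+\langle c\rangle$. So $\sigma\nu=\nu$ and $b=\nu^p=\nu$. Hence $\ell(b)=\sum_{s\in V}a(s)=\eta(g)$. ∎

In particular, $W$ has exponent $p^3$, and
$$P_W(x^{p^2})=1-\frac{(p-1)^2}{p^{d+1}}.$$
The generalised Hughes subgroup $\langle g\in W:g^{p^2}\ne1\rangle$ is nontrivial and has index at least $p^{d-1}$.

We shall also use the following estimate. If $v_1,\dots,v_m$ are independent and uniform in $V$, each nontrivial linear combination of them is uniform. Therefore
$$\Pr\big(c\in\langle v_1,\dots,v_m\rangle\big)<p^{m-d}.\tag{1}$$

### 2.2. Proof of Theorem D

If $V=0$, take $G=Z$. Otherwise let $C$ contain exactly one nonzero vector from each line of $V$. For each $c\in C$, choose a linear functional $\lambda_c$ on $V$ with $\lambda_c(c)=1$, and let $W_c,\pi_c,\eta_c,z_c$ be as above.

Let $H\le\prod_{c\in C}W_c$ consist of the tuples $(g_c)$ for which there is a $v\in V$ with
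$$\pi_c(g_c)=v\quad\text{and}\quad\eta_c(g_c)=\lambda_c(v)\qquad\text{for all }c\in C.$$
Sending such a tuple to $v$ is an epimorphism $H\to V$, because each $(\pi_c,\eta_c)$ is onto. Its kernel contains the central subgroup $Z_0=\prod_c\langle z_c\rangle$.

By Lemma 2.1, an element of $H$ above $0$ has trivial $p^2$-th power. An element above $\lambda c$, where $c\in C$ and $\lambda\neq0$, has $p^2$-th power $z_c^{\lambda}$.

Write $Z$ multiplicatively, define $\varphi:Z_0\to Z$ by $\varphi(z_c)=f(c)$, and put
$$G=(H\times Z)\big/\{(y,\varphi(y)^{-1}):y\in Z_0\}.$$
Then $Z$ embeds centrally in $G$, and $H\to V$ induces an epimorphism $\pi:G\to V$. In $G$ we have $z_c^\lambda=f(\lambda c)$. Since $Z$ is central of exponent dividing $p$, the required formula follows. ∎

**Corollary 2.2.** *The values of $P_G(x^{p^2})$ on finite $p$-groups are exactly the numbers $a/p^d$ with $d\ge0$, $1\le a\le p^d$ and $a\equiv1\pmod{p-1}$.*

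*Proof.* The number of generators of a nontrivial cyclic $p$-group is divisible by $p-1$, so every value has this form. Conversely, apply Theorem D to a homogeneous function $f:\mathbb F_p^d\to\mathbb F_p$ that vanishes on exactly $(a-1)/(p-1)$ lines. ∎

## 3. Powers of words and the Lévai–Pyber conjecture

### Proof of Theorem A(1)

Replacing $u$ by $u^{n/p^2}$, we may assume $n=p^2$. Let $u$ have $r$ variables.

Define regular wreath products $Q_0=1$ and $Q_{j+1}=C_p\wr Q_j$. By the Kaloujnine–Krasner embedding and induction, every finite $p$-group embeds in some $Q_j$. Free groups are residually finite-$p$, so $u$ is not a law in every $Q_j$. Thus there is a finite $p$-group $Q$ such that $u$ is a law in $Q$ but not in $C_p\wr Q$.

Put $G=W\wr Q$, with $W$ as in §2.1.

*The word $u^{p^2}$ is not a law in $G$.* Take a tuple on which $u$ fails in $C_p\wr Q$, and let $q_1,\dots,q_r$ be its image in $Q$. For any group $B$ and any $b_1,\dots,b_r\in B^Q$, the element $u(b_1q_1,\dots,b_rq_r)$ lies in $B^Q$. Each of its coordinates is a word in the $r|Q|$ entries of the $b_i$, and these words do not depend on $B$.

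One of these words is not a law in $C_p$. So some variable occurs in it with exponent sum $e$ prime to $p$. Take $B=W$, assign to this variable an element $g$ of order $p^3$, and assign 1 to all other variables. The resulting value of $u$ has a coordinate $g^e$ of order $p^3$.

*Random subgroups satisfy the law.* Choose $k$ independent uniform elements of $G$. Their $k|Q|$ base entries are independent and uniform in $W$. Let $W_0$ be the subgroup generated by these entries.

By (1), we have $c\notin\pi(W_0)$ with probability greater than $1-p^{k|Q|-d}$. In that event $W_0$ has exponent dividing $p^2$, by Lemma 2.1. The chosen elements lie in $W_0\wr Q$, which then satisfies the law $u^{p^2}$. Now let $d\to\infty$. ∎

### Proof of Theorem B(1)

The link between the conjecture and gaps in finite groups was observed in [AS]. By Theorem A(1), choose finite $p$-groups $G_i$ for $i\ge1$ with
$$1-\varepsilon2^{-i}<P_{G_i}(x^n)<1 .$$
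In $\prod_iG_i$, the solutions of $x^n=1$ have measure $\prod_iP_{G_i}(x^n)\ge1-\varepsilon$.

Every coset of an open subgroup contains a set of the form $\{g_1\}\times\dots\times\{g_m\}\times\prod_{i>m}G_i$. Such a set contains a non-solution, because $x^n$ is not a law in $G_{m+1}$. ∎

## 4. Engel words: proof of Theorem A(2)

Write $n=k+2$ with $k\ge1$. Let $V=\mathbb F_2^d$ with $d\ge2$, and let $0\ne c\in V$. Choose a character $\chi:V\to\{\pm1\}$ with $\chi(c)=-1$.

Let $E$ have generators $e_s$ ($s\in V$) and $z$, with $z$ central and
$$e_s^{2^k}=z^{2^k}=1,\qquad [e_s,e_{s+c}]=z^{\chi(s)},\qquad [e_s,e_{s'}]=1\quad(s'\ne s+c).$$
This is the central product of $2^{d-1}$ Heisenberg groups over $\mathbb Z/2^k$, one for each pair $\{s,s+c\}$. In particular, $\omega=z^{2^{k-1}}$ has order 2.

The maps $e_s\mapsto e_{s+v}$, $z\mapsto z^{\chi(v)}$ preserve the relations and define an action of $V$. Put $G=E\rtimes V$. For $k=1$ this is the group of §1.2.

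**Reduction modulo 2.** Let $D=\mathbb F_2^V$, with translations $\tau_v$. Let $\rho:E\to D$ be the equivariant homomorphism that records the exponents of the $e_s$ modulo 2. For $\alpha,\beta\in D$, define the following elements of $\mathbb F_2$:
$$|\alpha|=\sum_{s\in V}\alpha(s),\qquad B(\alpha,\beta)=\sum_{s\in V}\alpha(s)\beta(s+c),\qquad q(\alpha)=\sum_{s\in V/\langle c\rangle}\alpha(s)\alpha(s+c).$$
The quadratic form $q$ is translation-invariant and has polarisation $B$. Each $\tau_v$ is self-adjoint for $B$.

We have $(e_s^ie_{s+c}^j)^{2^k}=z^{\pm ij\binom{2^k}{2}}=\omega^{ij}$, and commutators in $E$ are bilinear. So for $g,h\in E$,
$$g^{2^k}=\omega^{q(\rho g)},\qquad [g,h]^{2^{k-1}}=\omega^{B(\rho g,\rho h)}.\tag{2}$$

Put $\delta(v)=1$ if $v=c$, and $\delta(v)=0$ otherwise. The terms of $\sum_s\alpha(s)\alpha(s+v+c)$ cancel in pairs unless $v=c$. Hence
$$q(\alpha+\tau_v\alpha)=B(\alpha,\tau_v\alpha)=\delta(v)|\alpha|.\tag{3}$$

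**Computing the Engel word.** Let $x=ug$ and $y=vh$, with $u,v\in V$ and $g,h\in E$. Put $\alpha=\rho g$ and $\beta=\rho h$. The elements $b=[x,y]$, $a=[b,y]$ and $y^2$ lie in $E$, and
$$\rho b=(1+\tau_v)\alpha+(1+\tau_u)\beta,\qquad \rho a=(1+\tau_v)\rho b,\qquad \rho(y^2)=(1+\tau_v)\beta .$$
Since $|\rho b|=0$, equations (2) and (3) give $a^{2^k}=1$.

Put $\zeta=[b,y^2]\in\langle z\rangle$. By (2), (3) and $(1+\tau_v)^2=0$, we have $\zeta^{2^{k-1}}=\omega^\theta$, where
$$\theta=B\big((1+\tau_v)(1+\tau_u)\beta,\ \beta\big)=|\beta|\big(\delta(u)+\delta(v)+\delta(u+v)\big).$$

Next, $aa^y=b^{-1}b^{y^2}=\zeta$. So the abelian group $\langle a,z\rangle$ is $y$-invariant. In additive notation, commutation with $y$ acts on it by
$$a\mapsto-2a+\zeta,\qquad \zeta\mapsto(\chi(v)-1)\zeta .$$
By induction, $k$ applications send $a$ to $(-2)^ka+\kappa(-2)^{k-1}\zeta$, where $\kappa=1$ if $\chi(v)=1$ and $\kappa=k$ if $\chi(v)=-1$. Since $a=[x,{}_2y]$, we obtain
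$$[x,{}_{k+2}\,y]=\omega^{\kappa|\beta|(\delta(u)+\delta(v)+\delta(u+v))}.\tag{4}$$

**Conclusion.** Take $u=c$, $0\neq v\in\ker\chi$ and $h=e_0$. Then (4) equals $\omega\ne1$, so $G$ is not $n$-Engel.

On the other hand, (4) shows that every subgroup whose image in $V$ does not contain $c$ is $n$-Engel. By (1), $m$ random elements generate such a subgroup with probability greater than $1-2^{m-d}$. Now let $d\to\infty$. ∎

## 5. Two generators

Let $F$ be the free group on $a,b$. For a normal subgroup $R$ of $p$-power index in $F$, put $\Phi(R)=R^p[R,R]$ and $M(R)=R/\Phi(R)$. Then $M(R)$ is a finite $\mathbb F_p[F/R]$-module. Write $\bar r$ for the image of $r\in R$ in $M(R)$.

**Lemma 5.1.** *Let $S\subseteq M(R)\setminus\{0\}$ be invariant under $F/R$ and under nonzero scalars. There is a normal subgroup $L\le\Phi(R)$ of $F$, of $p$-power index, such that for all $r\in R$,*
$$r^{p^2}\notin L\iff\bar r\in S .$$

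*Proof.* Apply Theorem D with $V=Z=M(R)$, taking $f(v)=v$ on $S$ and $f(v)=0$ elsewhere. This gives $\pi:G\to M(R)$. Since $R$ is free, the map $R\to M(R)$ lifts to a homomorphism $\psi:R\to G$.

Let $L$ be the intersection of the finitely many $F$-conjugates of $\ker\psi$. Then $L\le\Phi(R)$, and $R/L$ embeds in a finite power of $G$. Finally, $r^{p^2}\in L$ if and only if no $F$-conjugate of $r$ has image in $S$. By invariance of $S$, this means $\bar r\notin S$. ∎

### Proof of Theorem C

Let $m>1$ be a power of $p$. Let $R$ be the kernel of the map $F\to C_m$ that sends $a$ to 1 and $b$ to a generator. The Schreier basis $b^m$, $a^{b^i}$ ($0\le i<m$) shows that
$$M=M(R)\cong\mathbb F_p\oplus\mathbb F_p[C_m]$$
and that $\overline{[a,b]}\ne0$.

Let $S$ consist of the nonzero multiples of the conjugates of $\overline{[a,b]}$, so that $|S|\le pm$. Take $L$ from Lemma 5.1 and put $G=F/L$. Then $[a,b]^{p^2}\ne1$ in $G$.

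Fix $x,y\in G$ with $y\notin R/L$, and let $r$ be uniform in $R/L$. Since $[xr,y]=[x,y]^r[r,y]$, the image of $[xr,y]$ in $M$ is uniform on a coset of $M(y-1)$. If $y$ has order $o\ge2$ in $C_m$, this subspace has dimension $m-m/o\ge m/2$. Averaging over $x$ and $y$ gives
$$0<1-P_G\big([x,y]^{p^2}\big)\le \frac1m+pm\,p^{-m/2}.$$
The right side tends to 0 as $m\to\infty$. ∎

### Proof of Theorem B(2)

Let $\xi$ be a primitive complex $p$-th root of unity, and put $\Lambda=\mathbb Z[\xi]\rtimes\langle\xi\rangle$. This group is 2-generated, and every element outside $\mathbb Z[\xi]$ has order $p$. Fix an epimorphism $F\to\Lambda$.

For $j\ge0$, let $R_j$ be the preimage of $p^j\mathbb Z[\xi]$. It is normal in $F$ of index $m_j=p^{1+j(p-1)}$. Put $\Omega=F\setminus R_0$. For $x\in\Omega$ we have $x^p\in R_j$ for every $j$. Let $\theta_j(x)$ be the image of $x^p$ in $M(R_j)$.

The *density* of a union of cosets of a finite-index normal subgroup of $F$ is the proportion of cosets that it contains. Thus $\Omega$ has density $1-1/p$.

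**Step 1: $\theta_j$ is nowhere zero and has small fibres.** Fix $x\in\Omega$. The group $H=\langle x\rangle R_j$ has index $s=m_j/p$ in $F$, so it is free of rank $s+1$.

Since $H/R_j$ has order $p$, Nielsen transformations give a basis $h_0,\dots,h_s$ of $H$ with $h_1,\dots,h_s\in R_j$. Then $R_j$ has the Schreier basis
$$h_0^p,\qquad h_i^{h_0^l}\quad(1\le i\le s,\ 0\le l<p).$$
So $M(R_j)=\mathbb F_p\overline{h_0^p}\oplus N$, where the first summand is trivial and $N$ is a free $\mathbb F_p[H/R_j]$-module of rank $s$.

Write $xR_j=h_0^eR_j$ with $1\le e<p$. Let $\nu$ be the sum of the elements of $H/R_j$ in its group algebra. For $r\in R_j$,
$$\theta_j(h_0^er)=e\,\overline{h_0^p}+\bar r\nu .$$
The space $M(R_j)\nu=N\nu$ lies in $N$ and has dimension $s$. Hence $\theta_j$ is nonzero on $xR_j$, and is equidistributed there over $p^{s}$ values.

Let $S_j(x)$ be the set of nonzero multiples of conjugates of $\theta_j(x)$, and put
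$$B_j(x)=\{y\in\Omega:\theta_j(y)\in S_j(x)\}.$$
For fixed $j$, these sets are the classes of an equivalence relation on $\Omega$. Each is a union of cosets of $\Phi(R_j)$. Since $|S_j(x)|\le pm_j$, each has density at most
$$\delta_j=pm_j\,p^{-m_j/p},$$
and $\delta_j\to0$ as $j\to\infty$.

**Step 2: choosing where the equation fails.** Enumerate as $(N_i,C_i)$, $i\ge1$, all pairs in which $N_i\le R_0$ is a finite-index normal subgroup of $F$ and $C_i\subseteq\Omega$ is a coset of $N_i$.

We construct integers $j_i\geq i$, elements $x_i\in C_i$, sets $B_i=B_{j_i}(x_i)$, and finite sets $\varnothing=T_0\subseteq T_1\subseteq\dots\subseteq\Omega$ such that
$$\delta_{j_i}<\varepsilon2^{-i},\qquad T_i\ \subseteq\ \Omega\setminus(B_1\cup\dots\cup B_i)\ \subseteq\ T_iN_i.\tag{5}$$

Given $T_{i-1}$, choose $j_i\ge i$ so large that $\delta_{j_i}<\varepsilon2^{-i}$ and $|T_{i-1}|\delta_{j_i}$ is less than the density of $C_i$. Then choose $x_i\in C_i$ outside all the classes $B_{j_i}(t)$ with $t\in T_{i-1}$. The class $B_i$ is disjoint from $T_{i-1}$.

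To obtain $T_i$, adjoin to $T_{i-1}$ one element of $\Omega\setminus(B_1\cup\dots\cup B_i)$ from each coset of $N_i$ that meets this set. Then (5) holds. The set $T=\bigcup_iT_i$ is disjoint from every $B_i$.

**Step 3: the group.** Apply Lemma 5.1 to $R_{j_i}$ and $S_{j_i}(x_i)$, obtaining $L_i$. For $x\in\Omega$,
$$x^{p^3}\notin L_i\iff x\in B_i .$$
Put $\Gamma=F/\bigcap_iL_i$. It is 2-generated and residually finite-$p$. It maps onto $\Lambda$, because $L_i\le R_{j_i}$ and $j_i\to\infty$. In $\Gamma$ we have $t^{p^3}=1$ for all $t\in T$, and $x_i^{p^3}\ne1$ for all $i$.

Let $F/N$ be any finite quotient of $\Gamma$, and choose $i$ with $N_i=N\cap R_0$. Every $x\in T_iN_i$ satisfies $x^{p^3}\in N$. By (5),
$$P_{F/N}(x^{p^3})\ge1-1/p-\varepsilon .$$

Now take a coset of a finite-index subgroup of $\Gamma$. Its preimage in $F$ contains a coset $C$ of a finite-index normal subgroup of $F$ that lies in $R_0$. If $C\subseteq\Omega$, then $C$ contains some $x_i$. Otherwise $C\subseteq R_0$, and the image of $C$ in $\mathbb Z[\xi]$ contains a nonzero element, which has infinite order. In both cases the coset contains a non-solution of $x^{p^3}=1$.

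Finally, $\Gamma$ embeds densely in its pro-$p$ completion. The measure of the solution set there is the infimum of $P_G(x^{p^3})$ over the finite continuous quotients $G$, so it is at least $1-1/p-\varepsilon$. Each coset of an open subgroup meets $\Gamma$ in a coset of a finite-index subgroup, and so contains a non-solution. ∎

## 6. Unbounded exponent: proof of Theorem E

The semidirect product step below follows Khukhro, Moretó and Zarrin [KMZ], who used Wall's secretive $p$-groups. Theorem D supplies suitable groups of arbitrary rank and fixed exponent.

Choose a homogeneous function $f:\mathbb F_p^d\to\mathbb F_p$ that vanishes only at 0. Theorem D gives a finite $p$-group $G$, an epimorphism $\pi:G\to\mathbb F_p^d$, and a central element $z$ of order $p$. Whenever $\pi(g)\neq0$, the element $g^{p^2}$ generates $\langle z\rangle$.

Let $G$ act by translation on
$$M=\Big\{\varphi:G\to A\ :\ \sum_{i=0}^{p-1}\varphi(gz^i)=0\text{ for all }g\in G\Big\}\cong A^{|G|(p-1)/p}.$$
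Then $1+z+\dots+z^{p-1}$ annihilates $M$. Put $\Gamma=M\rtimes G$.

If $x\in\Gamma$ has nonzero image in $\mathbb F_p^d$, then $x^{p^2}=z^e\varphi$ with $1\le e<p$ and $\varphi\in M$. This element is nontrivial. Its $p$-th power lies in $M$ and equals $\varphi(1+z^e+\dots+z^{(p-1)e})=0$. So $x$ has order $p^3$. ∎

Taking $p=2$ and $A=\mathbb Z$ gives infinite, finitely generated, virtually abelian groups in which all elements outside a subgroup of arbitrarily large finite index have order 8.

There is also a consequence for the average element order $o(G)$. Answering a question of Jaikin-Zapirain, [KMZ] showed that no inequality $o(G)\ge o(N)^\gamma$ with fixed $\gamma>0$ holds for all finite groups $G$ and abelian normal subgroups $N$. Their primes grow as $\gamma\to0$. The following corollary rules out every lower bound that tends to infinity with $o(N)$, for each fixed prime.

**Corollary 6.1.** *There are finite $p$-groups $\Gamma$ with $o(\Gamma)\le p^3+1$ that have abelian normal subgroups of arbitrarily large average order.*

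*Proof.* Take $A=C_{p^j}$ and $d=j+2$ above. The elements above $0\in\mathbb F_p^d$ have $p^2$-th power in $M$, so their order is at most $p^{j+2}$. They form a proportion $p^{-d}$ of $\Gamma$. Thus $o(\Gamma)\le p^3+1$, while $o(M)\ge p^j/2$. ∎

## 7. Multilinear commutators: proof of Theorem F

All representations in this section are finite-dimensional and unitary, and all expectations are uniform. Operators carry the inner product $\langle X,Y\rangle=\operatorname{tr}(XY^*)$, where the trace is normalised by $\operatorname{tr}1=1$. For a representation $\rho$ of $G$, put
$$\Delta(a,b)=\|\rho(a)\rho(b)-\rho(b)\rho(a)\|^2=2-2\operatorname{Re}\operatorname{tr}\rho([a,b]).$$

**Lemma 7.1.** *Let $A$ and $B$ be normal subgroups of a finite group $G$. If $\rho$ is irreducible and $[A,B]\not\le\ker\rho$, then $\mathbb E_{a\in A,\,b\in B}\,\Delta(a,b)\ge1$.*

*Proof.* Let $\mathcal B$ be the linear span of $\rho(B)$. Let $\mathcal C\subseteq\mathcal B$ consist of the elements that commute with $\rho(A)$. Both are unital $*$-algebras invariant under conjugation by $G$, and $\mathcal C\ne\mathcal B$.

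Averaging over conjugation by $A$ is the orthogonal projection $\Pi:\mathcal B\to\mathcal C$. Hence
$$\mathbb E_{a\in A}\,\Delta(a,b)=2-2\|\Pi\rho(b)\|^2 .$$

By Clifford's theorem, the distinct irreducible constituents of $\rho|_B$ have a common degree $f$ and a common multiplicity. Say there are $h$ of them. Then $\mathcal B\cong M_f(\mathbb C)^h$, with inner product $\frac1{hf}\sum_i\operatorname{Tr}(X_iY_i^*)$, where $\operatorname{Tr}$ is the usual trace. Schur orthogonality gives
$$\mathbb E_{b\in B}|\langle X,\rho(b)\rangle|^2=\frac{\|X\|^2}{hf^2}=\frac{\|X\|^2}{\dim\mathcal B}\qquad(X\in\mathcal B).$$
Summing over an orthonormal basis of $\mathcal C$ yields
$$\mathbb E_{a,b}\,\Delta(a,b)=2-2\,\frac{\dim\mathcal C}{\dim\mathcal B}.$$
It remains to show that the orthogonal complement $\mathcal D$ of $\mathcal C$ in $\mathcal B$ satisfies $\dim\mathcal D\ge\dim\mathcal C$.

Let $p_1,\dots,p_l$ be the minimal central idempotents of $\mathcal C$. The sum over a $G$-orbit of them commutes with $\rho(G)$, so it is 1 by Schur's lemma. Thus $G$ permutes them transitively, and $\mathcal C\cong M_m(\mathbb C)^l$ for some $m$.

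The space $\mathcal D$ is a nonzero $G$-invariant $\mathcal C$-bimodule. By transitivity, $p_i\mathcal D\ne0$ for every $i$. So for each $i$, some $p_i\mathcal Dp_j$ is a nonzero $M_m(\mathbb C)$-bimodule, and therefore has dimension at least $m^2$. Hence $\dim\mathcal D\ge lm^2=\dim\mathcal C$. ∎

Write $w(G)$ for the subgroup generated by the values of $w$ in $G$.

**Proposition 7.2.** *Let $w$ be a multilinear commutator of weight $r$. For every representation $\rho$ of a finite group $G$ and every vector $\xi$,*
$$\mathbb E_{\mathbf x\in G^r}\|\rho(w(\mathbf x))\xi-\xi\|^2\ \ge\ 2^{1-r}\ \mathbb E_{g\in w(G)}\|\rho(g)\xi-\xi\|^2 .\tag{6}$$

*Proof.* We use induction on $r$. For $r=1$ the two sides are equal.

Let $w=[u,v]$, where $u$ and $v$ have weights $r_1$ and $r_2$. Put $A=u(G)$ and $B=v(G)$. Since $u$ and $v$ have disjoint variables, $w(G)=[A,B]$.

Both sides of (6) are additive over orthogonal sums of representations. So we may assume that $\rho$ is irreducible, that $\|\xi\|=1$, and that $w(G)\not\le\ker\rho$. The normal subgroup $w(G)$ then fixes no nonzero vector, so the right side of (6) equals $2^{2-r}$.

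The distribution of $w(\mathbf x)$ is conjugation-invariant, so $\mathbb E\,\rho(w(\mathbf x))$ is a scalar. The left side of (6) therefore equals
$$2-2\operatorname{Re}\mathbb E\operatorname{tr}\rho(w(\mathbf x))=\mathbb E_{\mathbf y,\mathbf z}\,\Delta\big(u(\mathbf y),v(\mathbf z)\big),$$
where $\mathbf y$ and $\mathbf z$ are independent.

Consider the conjugation representation of $G$ on operators. In it, $\Delta(a,b)$ is the squared distance by which $a$ moves the vector $\rho(b)$. It is also the squared distance by which $b$ moves $\rho(a)$. Apply the induction hypothesis in this representation, first to $u$ and then to $v$, and finish with Lemma 7.1:
$$\begin{aligned}\mathbb E_{\mathbf y,\mathbf z}\,\Delta\big(u(\mathbf y),v(\mathbf z)\big)&\ge2^{1-r_1}\,\mathbb E_{a\in A,\,\mathbf z}\,\Delta\big(a,v(\mathbf z)\big)\\&\ge2^{2-r}\,\mathbb E_{a\in A,\,b\in B}\,\Delta(a,b)\ \ge\ 2^{2-r}.\end{aligned}$$
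This proves (6). ∎

To prove Theorem F, apply (6) to the regular representation, with $\xi$ the basis vector at the identity. If $w(G)\neq1$, this gives
$$1-P_G(w)\ \ge\ 2^{1-r}\Big(1-\frac1{|w(G)|}\Big)\ \ge\ 2^{-r}.\qquad∎$$

## 8. What remains open

We have not decided whether $x^n$ has a gap for squarefree $n\ge5$. For a prime $n=p$, a gap would bound the index of a nontrivial Hughes subgroup in terms of $p$; see [AS].

We also do not settle the Larsen–Shalev problem [LS1], which asks whether a finitely generated residually finite group with a probabilistic identity must satisfy *some* law. The groups in Theorem B are solvable, so they satisfy a law.
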